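# Generic Hamiltonian perturbations of the Clifford torus end in a neck pinch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first singularity of the mean curvature flow of every small Hamiltonian perturbation of the Clifford torus in $\mathbb C^2$, with no symmetry assumption. On a submanifold of codimension two, the flow shrinks to a point and its rescaling converges to a Clifford torus. Every other perturbation forms a single Type II singularity, whose tangent flow is a transverse pair of special Lagrangian planes with the same angle. This confirms an expectation of Evans, Lotay and Schulze. We also find the sharp asymptotics of the singular time and answer their question about tori generated by ellipses.

## 1. Introduction

The Clifford torus $\mathbb T=\{|z_1|=|z_2|=\sqrt2\}$ evolves by mean curvature as $\sqrt{1-t}\,\mathbb T$. Its $C^1$-small Hamiltonian perturbations are the tori
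$$L[u]=\Big\{\Big(\sqrt{2(1+\partial_1u)}\,e^{i\alpha_1},\ \sqrt{2(1+\partial_2u)}\,e^{i\alpha_2}\Big)\Big\},$$
where $u=u(\alpha_1,\alpha_2)$ is a function on $T^2=(\mathbb R/2\pi\mathbb Z)^2$, taken modulo constants.

### Previous results

Evans, Lotay and Schulze [ELS, Theorem 1.1] proved that $\mathbb T$ is unstable under arbitrarily $C^k$-small Hamiltonian perturbations. They used the tori
$$L_{A_s}=\big\{\sqrt2\,(\cosh s\,e^{i\alpha_1}+\sinh s\,e^{-i\alpha_2},\ \sinh s\,e^{-i\alpha_1}+\cosh s\,e^{i\alpha_2})\big\},$$
which are generated by ellipses. For small $s\neq0$ they showed that the singularity is not modelled on $\mathbb T$, but did not identify it. They expected unstable perturbations to form a Type II singularity modelled on two transverse special Lagrangian planes with the same angle. They also asked whether this happens for $L_{A_s}$ for every $s\ne0$; see also [L, Example 2]. It is known for large $|s|$ [N1, Theorem C], [GSSZ].

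Neves [N2] produced singularities by $C^0$-small Hamiltonian perturbations. For rational flows of zero Maslov class, Lotay, Schulze and Székelyhidi [LSS] proved uniqueness of tangent flows consisting of two transverse planes, and Székelyhidi [Sz] constructed stable neck pinches. The constructions in [N2, Sz] start from surfaces that already contain a small neck, so they do not cover $C^1$-small perturbations of $\mathbb T$.

Neves [N3, Question 7.4] asked which tori converge to $\mathbb T$ after rescaling. Castro, Lerma and Miquel [CLM] answered this for tori lying in a round 3-sphere. Sun and Zhu [SZ] proved that any flow converging to $\mathbb T$ does so at rate $O(|\log(1-t)|^{-1/2})$.

### New results

Let $\lambda=\langle Jx,dx\rangle$ be the Liouville form and $\theta$ the Lagrangian angle. A Lagrangian torus is *normalised* if $[\lambda]=2[d\theta]$. Every torus Hamiltonian isotopic to $\mathbb T$ is normalised. A *flow* means a maximal smooth mean curvature flow of immersions $L_t$, $0\le t<T$, starting at an embedded normalised torus.

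**Definition.** A flow *ends in a neck pinch* at $x_0$ if $T<1$ and the following hold.

* **(P1)** Every $L_t$ is embedded, and the Gaussian density at $(x,T)$ is at most $1$ for $x\ne x_0$. Thus $x_0$ is the only singular point.
* **(P2)** As $t\to T$, the surfaces $(T-t)^{-1/2}(L_t-x_0)$ converge with multiplicity one to a union of two transverse Lagrangian planes through $0$ with the same Lagrangian angle.
* **(P3)** For $t$ near $T$, the part of this rescaled surface in $\bar B_3$ is an annulus.

Such a singularity is of Type II: in fact $(T-t)\max|A|^2\to\infty$ (Corollary 3). Moreover, along any sequence $t_k\uparrow T$, suitable rescalings of $L_{t_k}$ subconverge smoothly to a Lawlor neck (Lemma 6).

**Theorem A.** *Fix $\beta\in(0,1)$. There are a neighbourhood $\mathcal U$ of $0$ in $C^{2,\beta}(T^2)/\mathbb R$ and a $C^2$ submersion $G:\mathcal U\to\mathbb C$, with*
$$G(0)=0,\qquad DG(0)u=\frac1{2\pi^2}\int_{T^2}u\,e^{-i(\alpha_1+\alpha_2)},$$
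*such that for every smooth $u\in\mathcal U$ the flow of $L[u]$ behaves as follows.*

1. *If $G(u)=0$, then $T=1$. For some $x_0\in\mathbb C^2$ and $Q\in U(2)$, the surfaces $(1-t)^{-1/2}(L_t-x_0)$ converge to $Q\mathbb T$ at rate $O(1-t)$ in every $C^k$.*
2. *If $G(u)\ne0$, the flow ends in a neck pinch.*
3. *As $u\to0$ with $G(u)\neq0$,*
$$\log\frac1{1-T}=\frac{3+o(1)}{|G(u)|^2}.$$

In particular, an open and dense set of small Hamiltonian perturbations ends in a neck pinch. Theorem A also answers Neves's question near $\mathbb T$.

The second theorem is global. Put $\mu=|z_1|^2-|z_2|^2$ and $w=z_1z_2$. A closed curve $\Gamma\subset\mathbb C\setminus\{0\}$ defines a circle-invariant Lagrangian torus $L[\Gamma]=\{\mu=0,\ w\in\Gamma\}$.

**Theorem B.** *Let $\Gamma$ be a smooth closed convex curve of positive curvature enclosing $0$, scaled so that $L[\Gamma]$ is normalised.*

1. *Either $T=1$ and $(1-t)^{-1/2}L_t\to\mathbb T$ smoothly, or the flow of $L[\Gamma]$ ends in a neck pinch at $0$.*
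2. *In the second case, let $L_0^j\to L[\Gamma]$ be any smoothly convergent sequence of normalised tori. For large $j$ their flows end in neck pinches, at times $T_j\to T$.*
3. *The second case holds for $L_{A_s}$ for every $s\ne0$. As $s\to0$, $\log\frac1{1-T}\sim\frac3{4s^2}$.*

### Method and credit

A flow that leaves a small neighbourhood of $\mathbb T$ is almost circle-invariant when it does so (§7). We analyse invariant flows in §5, using the quotient picture of [LO], and prove in §6 that their pinches are stable.

Section 3 gives a version for monotone tori of a result of [LSS], with a short independent proof. The excess used there comes from [LSS], and the use of a primitive of $\lambda$ comes from [N1]. The idea that a smooth flow cannot switch between the two Lawlor necks is from [N2, Sz], and the embeddedness argument in Lemma 5 follows [Sz]. We replace the Floer-theoretic input of [Sz] by a continuity argument and a barrier.

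## 2. Conventions and standard facts

Along a flow, $H=J\nabla\theta$, and local lifts of $\theta$ solve the heat equation. By [N1, §2], $[\lambda]=2(1-t)[d\theta]$, and there is a function $\gamma$ with
$$d\gamma=2(1-t)\,d\theta-\lambda,\qquad(\partial_t-\Delta)\gamma=0.$$
We take $\gamma$ to have mean zero at $t=0$. It is bounded by the maximum principle.

Put $\rho=\frac1{4\pi}e^{-|x|^2/4}$ and $F(M)=\int_M\rho$. The Gaussian ratio
$$\Theta(x,t,r)=F\big(r^{-1}(L_{t-r^2}-x)\big)$$
is nondecreasing in $r$ [H]. Its limit as $r\to0$ is the density $\Theta(x,t)$. The density is upper semicontinuous, and is at least $1$ at points reached by the flow.

The entropy is the supremum of $F$ over translations and dilations. It is nonincreasing along the flow, and the entropy of $\mathbb T$ is $F(\mathbb T)=2\pi/e$ [CM, ELS].

Convergence of surfaces means convergence of Radon measures unless stated otherwise. Under an entropy bound, $F$ is continuous for this convergence. The *part* of an immersed surface in a set means the preimage of that set.

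We use White's regularity theorem [W] in the following form.

**(W)** There is $\varepsilon_W>0$ such that singular points and self-intersections have density at least $1+\varepsilon_W$, while all other points have density $0$ or $1$. Weak convergence of smooth flows is smooth wherever the limit is smooth with multiplicity one. This includes the final time, if the approximating flows are smooth at that time.

The *rescaled flow about* $(x_0,t_0)$ is $M_\tau=e^{\tau/2}(L_{t_0-e^{-\tau}}-x_0)$. Its normal velocity is $\phi=H+x^\perp/2$. Write $\square=e^{-\tau}(\partial_t-\Delta_{L_t})$. On $M_\tau$ this operator is $\partial_\tau-\Delta+\frac12x\cdot\nabla$. For functions $f$ on the flow and $\zeta\in C^1_c(\mathbb C^2)$,
$$\frac d{d\tau}\int f\rho=\int(\square f-f|\phi|^2)\rho,\qquad \frac d{d\tau}\int\zeta\rho=\int(D\zeta\cdot\phi-\zeta|\phi|^2)\rho.\tag{1}$$

## 3. A Łojasiewicz inequality on necks

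Fix a union $V=P_1\cup P_2$ of transverse Lagrangian planes through $0$. Their angles are not assumed equal. Call $M$ an *$\varepsilon$-neck* if:

* its part in the shell $\{1\le|x|\le5\}$ consists of two *sheets* $M^1,M^2$, where $M^i$ is the intersection of the shell with a graph over $P_i\cap\{\frac12\le|x|\le6\}$ of $C^4$ norm at most $\varepsilon$;
* its part in $\bar B_3$ is an annulus.

Consider the rescaled flow about $(x_0,t_0)$, where $t_0\le T$ and $t_0<1$, at times with $\nu:=e^{-\tau}/(1-t_0)\le1$. The function
$$\vartheta=\frac{\gamma+\langle Jx_0,x\rangle}{2(1-t_0)}$$
on $L_t$ is a globally defined substitute for the Lagrangian angle. On $M_\tau$ it satisfies
$$\square\vartheta=0,\qquad J\nabla\vartheta=H+\nu\phi.\tag{2}$$
Let $\Lambda$ bound both $|\vartheta|$ and the entropy. Constants in this section depend only on $V$ and $\Lambda$. Define
$$E(\tau)=\int_{M_\tau}(|H|^2+|x^\perp|^2)\rho,\qquad \mathcal A(\tau)=F(M_\tau)-2+\min_{m\in\mathbb R}\int_{M_\tau}(\vartheta-m)^2\rho.$$
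By (1) and (2),
$$\mathcal A(a)-\mathcal A(b)\ge c\int_a^bE\,d\tau,\qquad\Big|\frac d{d\tau}\int\zeta\rho\Big|\le C_\zeta(\sqrt E+E).\tag{3}$$
In particular $\int^\infty E\,d\tau\le C$.

**Lemma 1.** *There is $\varepsilon_0>0$ with the following property. Suppose $M_\tau$ is an $\varepsilon_0$-neck for $\tau\in[a,a+1]$, and $\mathcal E:=\int_a^{a+1}E\le\varepsilon_0$. Then at some $\tau_1\in[a,a+1]$,*
$$E(\tau_1)\le3\mathcal E,\qquad|\mathcal A(\tau_1)|\le C\mathcal E^{2/3}.$$
*Along any sequence of such flows and intervals with $\mathcal E\to0$, the sheets of $M_{\tau_1}$ subconverge to annuli in two transverse Lagrangian planes through $0$ with the same angle.*

*Proof.* Choose $\tau_1$ in the first third and $\tau_2$ in the last third of the interval, with $E(\tau_i)\le3\mathcal E$. Fix a smooth radial $\chi\ge0$, supported in $\{2<|x|<4\}$, with $\int_{\mathbb R^2}\chi=1$. Let $\langle f\rangle_i$ be the $\chi$-weighted mean of $f$ on $M^i$, and put $[f]=\langle f\rangle_1-\langle f\rangle_2$.

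*Step 1: the sheets at time $\tau_1$.* We have $\nabla^\perp x^\perp=-A(x^\top,\cdot)$. The sheets are two-dimensional and $|x^\top|\ge\frac12$ on them, so
$$|A|\le C(|H|+|\nabla x^\perp|).$$
Interpolating between $\|x^\perp\|^2_{L^2(M^i)}\le CE$ and the $C^3$ bound on $x^\perp$ gives $\int_{M^i}|A|^2\le CE^{2/3}$.

Let $\Pi$ be the normal projection. By the Poincaré inequality, some value $\Pi'$ of $\Pi$ on $M^i$ satisfies $\int_{M^i}|\Pi-\Pi'|^2\le CE^{2/3}$. Hence also $\int_{M^i}|\Pi'x|^2\le CE^{2/3}$. Orthogonal projection onto the plane $\ker\Pi'$ is injective on $M^i$, has Jacobian $1+O(|\Pi-\Pi'|^2)$, and changes $|x|^2$ by $|\Pi'x|^2$. Therefore
$$\Big|\int_{M^i}\chi-1\Big|\le C\mathcal E^{2/3}.\tag{4}$$

*Step 2: a primitive of $\lambda$.* The part $D$ of $M_\tau$ in $\bar B_5$ is an annulus, and $\theta$ is almost constant on each boundary circle. So $\theta$ has a real lift on $D$, continuous in $\tau$. Define $q$ on $D$ by
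$$\vartheta=(1+\nu)\theta-\tfrac12\nu q.\tag{5}$$
Then $dq=\lambda$ on $M_\tau$, so $|\nabla q|=|x^\perp|\le5$. Also $\square q=q-2\theta$.

At the times $\tau_1,\tau_2$ we have $\|\nabla q\|_{L^3(D)}\le C\mathcal E^{1/3}$. By Morrey's inequality, the intervals $q(M^1)$ and $q(M^2)$ have length at most $C\mathcal E^{1/3}$. Suppose a gap of length $2\ell$ and midpoint $m$ separates them. Then $f=(\ell-|q-m|)_+$ vanishes on both sheets. Its maximum is $\ell$, because $D$ is connected.

Since $\|H\|_{L^2(D)}$ is small, the Michael–Simon inequality gives $\|g\|_{L^2}\le C\|\nabla g\|_{L^1}$ for functions $g$ on $D$ vanishing on $\partial D$. The usual iteration [GT, proof of Theorem 7.10] and the area bound then give $\sup f\le C\|\nabla f\|_{L^3}$. Thus $\ell\le C\mathcal E^{1/3}$, and
$$|[q]|\le C\mathcal E^{1/3}\quad\text{at }\tau_1\text{ and }\tau_2.\tag{6}$$

*Step 3: the angles.* The vectors $H$ and $\phi$ are bounded on the sheets. Integration by parts and the Poincaré inequality give
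$$\tfrac d{d\tau}\langle f\rangle_i=\langle\square f\rangle_i+O(\|\nabla f\|_{L^2(M^i)}).$$
Consequently
$$[\theta]'=O(\sqrt E),\qquad\big(e^{a-\tau}[q]\big)'=-2e^{a-\tau}[\theta]+O(\sqrt E).$$
The first equation shows that $[\theta]$ oscillates by at most $C\mathcal E^{1/2}$. Integrating the second over $[\tau_1,\tau_2]$ and using (6) gives $|[\theta]|\le C\mathcal E^{1/3}$. Together with Step 1, this proves the last assertion of the lemma.

By (5), $|[\vartheta]|\le C\mathcal E^{1/3}$ at $\tau_1$. With $m=\langle\vartheta\rangle_1$, the Poincaré inequality now gives
$$\int_{M_{\tau_1}}(\vartheta-m)^2\chi\le C\mathcal E^{2/3}.\tag{7}$$

*Step 4: from $\chi$ to $\rho$.* Put $r=|x|$ and $h(r)=r^{-2}\int_0^r(\rho-\chi)(s)\,s\,ds$. This is a smooth function of $x$, and equals $-2\rho/r^2$ for $r\ge4$. Hence $(1+r)|h|+|h'|/r\le C\rho$. Moreover
$$\operatorname{div}_M(hx)=\rho-\chi-h'|x^\perp|^2/r.$$
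The divergence theorem, applied to $fhx$, gives
$$\Big|\int_Mf(\rho-\chi)\Big|\le CE\sup|f|+C\int_M|\nabla f|\rho.$$

Taking $f=1$ and using (4) gives $|F(M_{\tau_1})-2|\le C\mathcal E^{2/3}$. For $f=(\vartheta-m)^2$, the last term is at most $\frac12\int f\rho+CE$. So (7) gives $\int f\rho\le C\mathcal E^{2/3}$. ∎

In the situation of Lemma 1, let $d=\mathcal A(a)-\mathcal A(a+1)\ge c\,\mathcal E$. Every $s\in[\mathcal A(a+1),\mathcal A(a)]$ satisfies $|s|\le Cd^{2/3}$. Hence
$$\int_a^{a+1}\sqrt E\,d\tau\le C\sqrt d\le C\int_{\mathcal A(a+1)}^{\mathcal A(a)}|s|^{-3/4}\,ds.\tag{8}$$

**Proposition 2.** *Let $M^k_\tau$, $\tau\ge a_k-1$, be rescaled flows as above with a common $\Lambda$, and let $a_k\le b_k\le\infty$. Suppose that $M^k_{a_k}\to V$, that the part of $M^k_{a_k}$ in $\bar B_3$ is an annulus, and that $\sup_{[a_k-1,b_k]}|\mathcal A^k|\to0$. Then, uniformly for $\tau\in[a_k,b_k]$, the surfaces $M^k_\tau$ converge to $V$ and are $o(1)$-necks.*

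*Proof.* By (3), $\int_{a_k-1}^{b_k}E\to0$.

We first make an observation. Suppose $M^k_\tau\to V$ uniformly on $[a_k,\sigma_k]$, and put $\sigma_k'=\min(\sigma_k+1,b_k)$. By (3), the convergence extends to $[a_k-1,\sigma'_k]$. By (W), it is smooth away from $0$, uniformly on $[a_k,\sigma_k']$. The surfaces are then transverse to $\partial B_3$, so their parts in $\bar B_3$ remain annuli. Hence they are $o(1)$-necks on $[a_k,\sigma'_k]$. This applies in particular with $\sigma_k=a_k$.

Now let $\sigma_k\le b_k$ be maximal such that $M^k_\tau$ is an $\varepsilon_0$-neck on $[a_k,\sigma_k)$. Sum (8) over unit intervals, and use Cauchy–Schwarz on the remaining fraction of an interval. This gives $\int_{a_k}^{\sigma_k}\sqrt E\to0$. By (3), $M^k_\tau\to V$ uniformly on $[a_k,\sigma_k]$. The observation forces $\sigma_k=b_k$ for large $k$, and gives the conclusion. ∎

**Corollary 3.** *Suppose a rescaled flow $M_\tau$ as above satisfies one of the following:*

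* *(a) $M_\tau$ is an $\varepsilon_0$-neck for all large $\tau$;*
* *(b) $M_{\tau_k}\to V$ for some $\tau_k\to\infty$, and the part of $M_{\tau_k}$ in $\bar B_3$ is an annulus.*

*Then $\mathcal A(\tau)\to0$ and $\max_{M_\tau}|A|\to\infty$. Moreover $t_0=T$, and (P2) and (P3) hold at $x_0$.*

*Proof.* In case (b), $\int^\infty E<\infty$ and the observation above show that $M_\tau$ is an $\varepsilon_0$-neck on $[\tau_k,\tau_k+1]$ for large $k$. So in both cases Lemma 1 and monotonicity give $\mathcal A\to0$. By Proposition 2, (b) implies (a).

Assume (a). By (8), $\int^\infty\sqrt E<\infty$, so $M_\tau$ converges. Since $E\to0$ along a sequence, the limit is a stationary varifold with $x^\perp=0$, and hence a cone. By Lemma 1 it is a transverse pair of planes with the same angle.

A path in $\bar B_3$ joining the two sheets contains a point whose tangent plane is a definite distance from both limit planes. If the curvature were bounded along a sequence, a disc of definite size about this point would contradict the convergence. So $\max_{M_\tau}|A|\to\infty$, which implies $t_0=T$. ∎

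## 4. Flows close to a neck pinch

In this section $L_t$ ends in a neck pinch at $0$, with limit planes $V$ of angle $\theta_V$. Let $L^j_t$, $0\le t<T_j$, be flows with $L_0^j\to L_0$ smoothly. The constant sequence is allowed. Then $L^j_t\to L_t$ smoothly on compact subsets of $[0,T)$, so $\liminf T_j\ge T$.

The form $\operatorname{Re}(e^{-i\theta_V}dz_1\wedge dz_2)$ is the Kähler form of another orthogonal complex structure. Choose complex linear coordinates $\xi,\eta$ for this structure with $V=\{\xi\eta=0\}$. The original symplectic form is the real part of a nonzero multiple of $d\xi\wedge d\eta$. By Stokes' theorem, the integral of $\lambda$ around the circle $\{|\xi|=1,\ \xi\eta=c\}$ is therefore a nonzero real-linear function of $c$.

Multiplying $\xi$ by a constant, we arrange that this integral vanishes exactly for real $c$. Put
$$N_c=\{\xi\eta=c\},\qquad c\in\mathbb R.$$
Then $N_0=V$. The surfaces $N_c$ with $c\ne0$ are the *Lawlor necks*. No $N_c$ lies in a real affine hyperplane.

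Call a sequence $(j_k,x_k,t_k,r_k)$ *admissible* if $j_k\to\infty$, $x_k\to0$, $t_k\to T$, $t_k\le T_{j_k}$ and $r_k\to0$. Its *blow-ups* are the flows
$$\hat L^k_s=r_k^{-1}\big(L^{j_k}_{t_k+r_k^2s}-x_k\big).$$

**Lemma 4.** *For every admissible sequence:*

* *(a) $\limsup F(\hat L^k_{-1})\le2$. If $F(\hat L^k_{-1})\to2$, then $\hat L^k_{-1}$ converges to $V$ and is an $o(1)$-neck.*
* *(b) A subsequence of the blow-ups converges for $s<0$ to a static flow $\Sigma$. The limit is empty, a multiplicity-one plane, or a translate of some $N_c$ with $c\in\mathbb R$.*

*Proof.* Let $M^k_\tau$ be the rescaled flow of $L^{j_k}$ about $(x_k,t_k)$. These flows have a common bound $\Lambda$, and $\hat L^k_{-1}=M^k_{b_k}$ with $b_k=-2\log r_k$. On bounded $\tau$-intervals they converge smoothly to the rescaled flow of $L$ about $(0,T)$.

By Corollary 3, we can choose $a_k\to\infty$, with $a_k\le b_k/2$, so slowly that $M^k_{a_k}$ is an $o(1)$-neck converging to $V$, and
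$$\mathcal A^k(a_k-1)\to0,\qquad\int_{M^k_{a_k}}\big(1-\cos(\theta-\theta_V)\big)\rho\to0.$$
Since $F(M^k_{b_k})-2\le\mathcal A^k(b_k)\le\mathcal A^k(a_k-1)$, part (a) follows from Proposition 2.

For (b), equation (1) gives
$$2\int_{a_k}^\infty\!\!\int|\nabla\vartheta|^2\rho\le\mathcal A^k(a_k)+2-F(M^k_{a_k})\le o(1).$$
Also $\iint|\phi|^2\rho\le\Lambda$, and $\nu\to0$ uniformly for $\tau\ge a_k$. So (2) gives $\int_{a_k}^\infty\int|H|^2\rho\to0$. Since $\square(1-\cos(\theta-\theta_V))\le|H|^2$, it follows that
$$\sup_{\tau\ge a_k}\int_{M^k_\tau}\big(1-\cos(\theta-\theta_V)\big)\rho\to0.$$

Thus $\hat L^k_{-1}$ subconverges, both as currents and as measures, to an integral cycle $\Sigma$ calibrated by the new Kähler form. By King's theorem [K], $\Sigma$ is a complex curve with positive integer multiplicities. Since $\iint|H|^2\to0$ locally, $\hat L^k_s\to\Sigma$ for every $s<0$.

By (a), applied at the scales $Rr_k$ for fixed $R$, the density of $\Sigma$ at infinity is at most $2$. A complex curve with finite density at infinity is algebraic, with degree equal to that density [St]. Degrees $0$ and $1$ give the empty set and a plane.

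Suppose the degree is $2$. Apply (a) at scales $R_kr_k$, with $R_k\to\infty$ slowly. It shows that the tangent cone of $\Sigma$ at infinity is $V$. So $\Sigma$ is a translate of $\{\xi\eta=c\}$ for some $c\in\mathbb C$.

If $c\ne0$, the convergence is smooth by (W). Loops in $\hat L^k_{-1}$ converging to a core circle of $\Sigma$ have $\int d\theta=0$. They therefore have $\int\lambda=0$, since $[\lambda]$ is a multiple of $[d\theta]$. Hence $c$ is real. ∎

**Lemma 5.** *There is $\delta\in(0,1-T)$ such that the following holds for large $j$. The surface $L^j_t$ is embedded whenever $t<T_j$ and $t\le T+\delta$. If $T_j\le T+\delta$, then $L^j$ ends in a neck pinch.*

*Proof.* Let $(x_k,t_k)$ be points of density greater than $1$ for $L^{j_k}$, where $j_k\to\infty$, $t_k\le T_{j_k}$ and $\limsup t_k\le T$. By (W), upper semicontinuity and (P1), these points converge to $(0,T)$.

For any $r_k\to0$, every limit in Lemma 4(b) has density at least $1+\varepsilon_W$ at $0$, and so equals $V$. By Lemma 4(a), $\hat L^k_{-1}$ is an $o(1)$-neck. The sequence $r_k$ was arbitrary. So for large $k$ the rescaled flow about $(x_k,t_k)$ is an $\varepsilon_0$-neck for all large $\tau$. By Corollary 3, $t_k=T_{j_k}$, and (P2) and (P3) hold at $x_k$.

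If $(x'_k,t_k)$ were a second such point, then blowing up at scale $|x_k-x'_k|$ would give a limit with two points of density greater than $1$. Lemma 4(b) excludes this.

The lemma now follows by contradiction, taking $\delta=1/k$. ∎

Fix $r_0>0$ with $r_0^2<T/2$. A *waist* of $L^j$ is a triple $(x,t,r)$, with $T/2<t<T_j$ and $0<r\le r_0$, such that
$$\Theta_j(x,t,r)=\max_{x'}\Theta_j(x',t,r)=\tfrac32.$$

**Lemma 6.** *Every sequence of waists with $j_k\to\infty$ and $t_k\to T$ is admissible. Its blow-ups subconverge smoothly, up to $s=0$, to a translate of some $N_c$ with $c\neq0$. Moreover, for small $\delta$ and large $j$, the following hold at times $t<T_j$ with $|t-T|\le\delta$.*

* *(a) There is a waist at every such time.*
* *(b) The rescaled flow about a waist $(x,t,r)$ is an $\varepsilon_0$-neck whenever $r/\delta\le e^{-\tau/2}\le\delta$.*
* *(c) There is a sign $\sigma_j$, depending only on $j$, such that in the convergence above $\sigma_{j_k}=\operatorname{sign}c$ for large $k$.*

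*Proof.* For fixed $r$ we have $\Theta_{j_k}(0,t_k,r)\to\Theta(0,T,r)\ge2$. So a sequence of waists has $r_k\to0$. By upper semicontinuity and (P1), $x_k\to0$. Each limit $\Sigma$ satisfies $\max_xF(\Sigma-x)=\frac32$. This excludes the empty set, planes and translates of $V$. Smooth convergence follows from (W).

(a) By Lemma 5, $\max_x\Theta_j(x,t,r)\to1$ as $r\to0$, locally uniformly in $t$. This maximum exceeds $\frac32$ at $r=r_0$, so a waist exists. The same argument shows that, for fixed $j$, the waists over a compact interval of such times form a compact set.

(b) Otherwise there are an admissible sequence of waists and scales $r'_k\to0$, with $r_k'/r_k\to\infty$, at which the flow is not an $\varepsilon_0$-neck. Since $N_c$ has density $2$ at infinity, monotonicity gives $\liminf\Theta_{j_k}(x_k,t_k,r'_k)\ge2$. This contradicts Lemma 4(a).

(c) The possible limits of waists form a compact set of measures. It splits into two disjoint compact sets according to the sign of $c$. For small $\delta$ and large $j$, the surface $r^{-1}(L^j_{t-r^2}-x)$ of each waist is close to exactly one of these sets. This defines a locally constant sign on the set of waists. We must show that it is constant for fixed $j$.

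The times carrying a waist of a given sign form a relatively closed set. By (a) and connectedness, it suffices to show that waists at the same time have the same sign.

If this fails for arbitrarily small $\delta$ and large $j$, there are admissible sequences of waists $(x_k,t_k,r_k)$ and $(x_k',t_k,r_k')$ with opposite signs and $r_k\le r'_k$. Blow up about $(x_k,t_k)$ at scale $d_k=\max(r'_k,|x_k-x'_k|)$, and pass to a limit $\Sigma$.

Suppose $r_k/d_k\to0$ along a subsequence. Then $\Sigma$ has density at least $\frac32$ at $0$, so $\Sigma=V$. Hence $\Theta_{j_k}(x_k,t_k,\epsilon d_k)\to2$ for every $\epsilon>0$, which forces $r'_k/d_k\to0$. But then $d_k=|x_k-x'_k|$, and $V$ has a second point of density at least $\frac32$. This is impossible.

So $r_k$, $r_k'$ and $d_k$ are comparable. The limits of both waists are then translates of dilates of $\Sigma$. They have the same sign, a contradiction. ∎

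## 5. Convex invariant tori: proof of Theorem B(1)

### The equations

Write $z_j=\sqrt{2I_j}\,e^{i\alpha_j}$. On a Lagrangian graph $I_j=I_j(\alpha)$ we have $dz_j=iz_j(d\alpha_j-i\,dI_j/2I_j)$. Therefore
$$\theta=\pi+\alpha_1+\alpha_2-\arg\det\Big(\delta_{jk}+\frac{i\,\partial_kI_j}{2I_j}\Big),\tag{9}$$
and mean curvature flow is $\partial_tI_j=-\partial_j\theta$.

If $\Gamma=\{2I(\psi)e^{i\psi}\}$, then $L[\Gamma]$ is the graph $I_1=I_2=I(\psi)$, where $\psi=\alpha_1+\alpha_2$. It is normalised exactly when $I$ has mean $1$. The flow becomes
$$I_t=\big(\arctan(I'/I)\big)'-1,\qquad\text{so}\qquad\int_0^{2\pi}I\,d\psi=2\pi(1-t).\tag{10}$$

Let $K_t$ be the closed region bounded by $\Gamma_t$. Write $r=|w|$. Let $n$ be the outer normal, $p=\langle w,n\rangle$, and $\kappa$ the curvature. Equation (10) says that $\Gamma_t$ moves inward with speed $2r\kappa$. With $s$ denoting arclength, $r_{ss}=p^2/r^3-\kappa p/r$. Hence
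$$\kappa_t=(2r\kappa)_{ss}+2r\kappa^3=2r\kappa_{ss}+4r_s\kappa_s+2r\kappa\Big(\frac{p^2}{r^4}-\frac{p\kappa}{r^2}+\kappa^2\Big).$$
The last bracket is nonnegative, so $\kappa\ge\kappa_0:=\min_\Gamma\kappa>0$. Thus the $K_t$ are nested convex sets.

While $\min I$ stays bounded below, convexity bounds $I'$. Then (10) is uniformly parabolic and the solution continues. Conversely, the flow cannot reach $0$ as an immersion, since a circle orbit would collapse. So $T\le1$, and $\min I\to0$ as $t\to T$.

Let $M_\tau$ be the rescaled flow about $(0,T)$. Its profile curve bounds $K^\tau=e^\tau K_{T-e^{-\tau}}$. The map $w$ pushes area on $M_\tau$ forward to $2\pi$ times length on $\partial K^\tau$.

Every sequence $\tau_k\to\infty$ has a subsequence along which $K^{\tau_k}$ converges locally to a closed convex set $K\ni0$. The length measures converge to length on $\partial K$, doubled if $K$ is one-dimensional. Since $F(M_\tau)\ge1$, the set $K$ is neither a point nor $\mathbb C$.

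We also record a fact about planes. A Lagrangian contained in $\{\mu=0\}$ is tangent to $JD\mu$, which generates the circle action. So the Lagrangian planes through $0$ in $\{\mu=0\}$ are the planes $\{z_2=e^{i\psi}\bar z_1\}$. Such a plane lies over the ray $\arg w=\psi$ and has angle $\psi+\pi/2$ modulo $\pi$. Therefore:

**(R)** Planes over distinct rays are transverse. If they have the same Lagrangian angle, the rays are opposite.

### The case $T<1$

By (10), $K_T=\bigcap_tK_t$ has nonempty interior, and $0\in\partial K_T$. Near a point of $\partial K_T\setminus\{0\}$, the curves $\Gamma_t$ are uniformly Lipschitz graphs solving a uniformly parabolic equation. They are therefore smooth there up to time $T$. This proves (P1).

Choose $\tau_k\to\infty$ with $E(\tau_k)\to0$. The limit $K$ contains $K_T$, so it has interior. Since $|x^\perp|^2=2p^2/r$, we get $p=0$ almost everywhere on $\partial K$. Thus $K$ is a sector with vertex $0$ and angle in $(0,\pi]$, and $M_{\tau_k}$ converges to two transverse planes.

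For large $k$, the set $\partial K^{\tau_k}\cap\{|w|\le9/2\}$ is a single arc. So the part of $M_{\tau_k}$ in $\bar B_3$ is an annulus. Corollary 3 gives (P2) and (P3), and the flow ends in a neck pinch.

By (R), $K^\tau$ converges to a half-plane. After a unitary rotation, this half-plane is $\{\operatorname{Im}w\le0\}$. Since $\kappa\ge\kappa_0$, the set $K_t$ lies in the disc of radius $1/\kappa_0$ tangent to it at any given boundary point (Blaschke's rolling theorem). Apply this at the boundary point nearest to $0$, where the outer normal tends to $i$. Letting $t\to T$ gives
$$K_T\subset\big\{\operatorname{Im}w+\tfrac12\kappa_0|w|^2\le0\big\}.\tag{11}$$

### The case $T=1$

Now $\int_{K^\tau}r^{-1}=4\pi$, and $\partial K^\tau$ has outward speed $p-2r\kappa$. For compactly supported Lipschitz $\zeta$, the divergence theorem gives
$$\frac d{d\tau}\int_{K^\tau}\frac\zeta{2r}=\int_{K^\tau}\frac{\zeta+w\cdot D\zeta}{2r}-\int_{\partial K^\tau}\zeta\kappa\,ds.\tag{12}$$

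Since $\int_Kr^{-1}<\infty$, a limit $K$ is either one-dimensional or compact with interior. In both cases it is determined by the limit measure. By (1), $\iint|\phi|^2\rho<\infty$, and so $M_{\tau_k+\sigma}$ has the same limit for all bounded $\sigma$. Thus $K^{\tau_k+\sigma}\to K$ uniformly for bounded $\sigma$.

*Suppose $K$ is compact with interior.* As before, the convergence is smooth away from $0$. So $p=2r\kappa$ on the connected set $\partial K\setminus\{0\}$. Since $p_s=\kappa rr_s$, the function $pe^{-r/2}$ is constant there. It is positive at the farthest point from $0$. As $r\ge p$, the boundary stays away from $0$. By Lemma 7 below, $K$ is the disc of radius $2$ about $0$. In this case $F(M_{\tau_k})\to2\pi/e$.

*Suppose $K$ is one-dimensional.* Integrate (12) over $[\tau_k,\tau_k+1]$. The area terms tend to zero, so $\iint\zeta\kappa\to0$. Near an endpoint of $K$ the curves would have total curvature at least $\pi-o(1)$. Hence $K$ is a full line through $0$. In this case $F(M_{\tau_k})\to4$.

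Since $F(M_\tau)$ converges, either all limits are the disc or all limits are lines. We exclude lines. Fix a nonzero smooth cutoff $\chi(r)\ge0$ and put $m(\tau)=\int_{K^\tau}\chi$. If all limits are lines, then $m>0$ and $m\to0$.

At a large time $\tau$, use a coordinate $y$ along a nearby limit line. The curve consists of two $C^1$-small graphs over $[-R,R]$, where $R\to\infty$ as $\tau\to\infty$. The width $g(y)$ between the graphs is positive and concave. On bounded intervals this implies
$$g=(1+o(1))\,g(0),\qquad\int|g''|\,dy=o(g(0)).$$
Take $\zeta=2r\chi$ in (12). The curvature term is $o(g(0))$, and
$$\int_{\mathbb R}\big(2\chi(|y|)+|y|\chi'(|y|)\big)\,dy=\int_{\mathbb R}\chi(|y|)\,dy.$$
Therefore $m'=(1+o(1))m>0$, which contradicts $m\to0$.

So all limits are the disc, and $M_\tau\to\mathbb T$ smoothly. To complete the proof of Theorem B(1), it remains to prove the following lemma. Invariant shrinkers were studied by Anciaux [An]; we give a direct proof of the case we need.

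**Lemma 7.** *The only positive $2\pi$-periodic solution of $(\arctan(I'/I))'=1-I$ is $I\equiv1$.*

*Proof.* Put $y=1-I$ and $f=Ie^{1-I}=(1-y)e^y$. The quantity $c=fI/\sqrt{I^2+I'^2}$ is conserved. A nonconstant solution has $0<c<1$ and oscillates between the two roots of $f=c$.

For $f\in(0,1)$, let $y_-<0<y_+$ be the two corresponding values of $y$. Since $df/f=y\,dI/I$, the least period is
$$P=2\int_c^1\Big(\frac1{y_+}+\frac1{|y_-|}\Big)\frac{c\,df}{f\sqrt{f^2-c^2}}.$$
The substitution $g=f^{-2}$ gives
$$\int_c^1\frac{c\,df}{f\sqrt{f^2-c^2}\sqrt{1-f^2}}=\frac\pi2.$$
We claim that
$$\frac1{\sqrt{1-f^2}}<\frac1{y_+}+\frac1{|y_-|}<\frac2{\sqrt{1-f^2}}.$$
This gives $\pi<P<2\pi$, so $2\pi$ is not a period.

For $0<y<1$ we have $e^{2y}<\frac{1+y}{1-y}$, which says $y_+^2<1-f^2$. This proves the left inequality.

The right inequality follows by adding the cases $y=y_\pm$ of
$$\frac1{|y|}-\frac{\operatorname{sign}y}3<\frac1{\sqrt{1-f^2}}\qquad(y<1,\ y\ne0).$$
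This last inequality is equivalent to
$$(3-y)^2(1-y)^2e^{2y}>(3-4y)(3+2y).$$
It is clear unless $-\frac32<y<\frac34$. On that interval, the logarithm of the ratio of the two sides vanishes at $0$ and has derivative
$$\frac{4y^3(9-4y)}{(1-y)(3-y)(3-4y)(3+2y)},$$
which has the sign of $y$. ∎

## 6. Stability of the pinch: proof of Theorem B(2)

We are in the setting of §4, with $V=\{\mu=0,\ \operatorname{Im}w=0\}$. Up to complex conjugation, we may take $\xi=(z_1-\bar z_2)/2i$ and $\eta=\bar z_1+z_2$. Then $\xi\eta=\operatorname{Im}w-i\mu/2$, and the integral of $\lambda$ around a circle orbit is $2\pi\mu$. So
$$N_c=\{\mu=0,\ \operatorname{Im}w=c\}.$$

By Lemma 5, it suffices to prove $\limsup T_j\le T$. Suppose this fails. After passing to a subsequence and decreasing $\delta$, we have $T_j>T+\delta$ for all $j$, and the sign $\sigma_j=\sigma$ of Lemma 6 is independent of $j$. We will show that $\sigma$ is positive before time $T$ and negative after it.

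**Step 1: a barrier.** Let
$$f=\operatorname{Im}w+\tfrac12\kappa_0|w|^2+2\kappa_0(t-T)|w|.$$
We claim that, uniformly on $L^j_t$ for $T\le t\le T+\delta$,
$$\mu\to0,\qquad f\le o(1).\tag{13}$$

The Hessian of $\mu$ has zero trace on every Lagrangian plane, so $(\partial_t-\Delta)\mu=0$. The maximum principle gives $\mu\to0$.

By comparison with shrinking spheres, $L^j_T$ lies within distance $2\sqrt{T-t}$ of $L^j_t$ for $t<T$. With (11), this gives $f\le o(1)$ at time $T$.

Choose $\Lambda_j\to\infty$ with $\Lambda_j\sup_{L^j}|\mu|\to0$, and suppose (13) fails. Then for some $\epsilon>0$, along a subsequence, the function
$$f+\Lambda_j\mu^2-\epsilon(t-T)$$
has a maximum over $T\le t\le T+\delta$ that is bounded below by a positive constant. The maximum is attained at a time greater than $T$, at a point where $w$ is bounded away from $0$. At that point, with tangent plane $P_j$,
$$\nabla f=-2\Lambda_j\mu\nabla\mu\to0,\qquad f_t-\operatorname{tr}_{P_j}D^2f\ge\epsilon+2\Lambda_j|\nabla\mu|^2.$$
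In the limit we obtain a point $x=(z_1,z_2)\ne0$ with $\mu(x)=0$, and a Lagrangian plane $P$, such that
$$d\mu|_P=0,\qquad df|_P=0,\qquad f_t-\operatorname{tr}_PD^2f\ge\epsilon.\tag{14}$$

The first condition implies that $P$ has an orthonormal basis
$$e_1=(iz_1,-iz_2)/|x|,\qquad e_2=e^{i\varphi}(z_1,z_2)/|x|$$
for some $\varphi\in\mathbb R$. Direct computation gives
$$dw(e_1)=0,\qquad|dw(e_2)|^2=2|w|,\qquad\operatorname{tr}_PD^2w=\frac{2\cos\varphi}{|x|}\,dw(e_2).$$
Regard $f$ as a function of $w$. Since $df(e_2)=0$, the term involving $\operatorname{tr}_PD^2w$ drops out of the chain rule. As $|w|$ is a convex function of $w$,
$$\operatorname{tr}_PD^2f=D^2_wf\big(dw(e_2),dw(e_2)\big)\ge2\kappa_0|w|=f_t.$$
This contradicts (14), and proves (13).

**Step 2: for fixed $t\in(T,T+\delta)$, the scales of the waists at time $t$ are bounded below as $j\to\infty$.**

By (13), the surfaces $L^j_{t'}$ with $(T+t)/2\le t'\le t$ lie within some distance $d_j\to0$ of the cone
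$$Z=\{\mu=0,\ \operatorname{Im}w\le-\kappa_0(t-T)|w|\}.$$
Suppose there are waists $(x_j,t,r_j)$ with $r_j\to0$ and $x_j\to x_\infty$.

Let $m$ be a large integer. By Lemma 6(b), for large $j$ the rescaled flow about $(x_j,t)$ is an $\varepsilon_0$-neck on $[m,2m]$. Choose $j=j(m)$ so large that also $e^m(d_j+|x_j-x_\infty|)\le1/m$. By (3), some unit subinterval of $[m,2m]$ has $\mathcal E\le C/m$.

Let $m\to\infty$. Lemma 1 gives annuli in two transverse Lagrangian planes through $0$ with the same angle. These annuli lie in a limit of dilations of $Z-x_\infty$ by factors tending to infinity.

If $x_\infty\ne0$, that limit lies in a hyperplane, because $\{\mu=0\}$ is smooth away from $0$. This contradicts transversality. If $x_\infty=0$, both planes lie in $Z$. By (R), $w(Z)$ then contains two opposite rays, which is false.

**Step 3: the sign.** We first observe the following. Consider an admissible sequence of waists whose blow-ups converge to a translate of $N_c$. Suppose that, in a fixed ball about $0$, the surface $L^{j_k}_{t_k}$ lies within distance $o(r_k)$ of a closed cone $Y\subset\{\mu=0\}$. *Then $N_c\subset Y$.*

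Indeed, $x_k/r_k$ is bounded, since otherwise the limit would lie in a hyperplane. Hence $N_c+a\subset Y$ for some $a$. The affine function $\mu(x+a)-\mu(x)$ vanishes on $N_c$, and so vanishes identically. This gives $a=0$.

*Before time $T$.* The convex set $K_T$ has interior, contains $0$, and lies in the lower half-plane. So near $0$ it contains an open sector $S$ of the lower half-plane with vertex $0$. Thus, in a fixed ball, every $L_t$ with $t<T$ lies in
$$Y=\{\mu=0,\ w\notin S\}.$$
For fixed $t<T$, the scales of the waists are bounded below as $j\to\infty$, by smooth convergence. Take $t_k\uparrow T$, and let $j_k\to\infty$ fast enough. The observation shows that the line $\{\operatorname{Im}w=c\}$ misses $S$. Since $c\ne0$, we get $c>0$. So $\sigma$ is positive.

*After time $T$.* Take $t_k\downarrow T$, and let $j_k\to\infty$ fast enough. By Steps 1 and 2, the observation applies with
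$$Y=\{\mu=0,\ \operatorname{Im}w\le0\}.$$
Hence $c<0$, and $\sigma$ is negative.

This contradiction proves Theorem B(2). ∎

## 7. Dynamics near the Clifford torus

By (9), the rescaled flow of $L[u]$ about $(0,1)$ is given, modulo constants, by
$$u_\tau=\arg\det\Big(\delta_{jk}+\frac{i\,\partial_j\partial_ku}{2(1+\partial_ju)}\Big)+u.\tag{15}$$
The linearisation at $0$ is $\frac12\Delta+1$. It has eigenvalue $1-|k|^2/2$ on $e^{ik\cdot\alpha}$.

Let $\Psi$ be the time-one map of (15). By the implicit function theorem in parabolic Hölder spaces and interior Schauder estimates, $\Psi$ is a smooth map from a neighbourhood of $0$ in $C^{2,\beta}$ to each $C^m$. Moreover $\|\Psi u\|_{C^m}\le C_m\|u\|_{C^{2,\beta}}$.

### Removing rigid motions

Let $X\subset H^4(T^2)\subset C^{2,\beta}$ consist of the functions whose Fourier coefficients vanish at $0$, $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,-1)$. Write $\|\cdot\|$ for the $H^4$ norm.

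The real and imaginary parts of $z_1$, $z_2$ and $z_1\bar z_2$ are Hamiltonians of affine unitary motions. Their restrictions to $\mathbb T$ span exactly the six nonconstant modes just removed. By the implicit function theorem, there is a unique small combination of these Hamiltonians whose time-one motion takes $L[\Psi u]$ to a torus $L[\Phi u]$ with $\Phi u\in X$. This motion has size $O(\|u\|_{C^{2,\beta}})$. The map $\Phi$ has the same smoothness and smoothing properties as $\Psi$.

Put $u_n=\Phi^nu$. While the iterates are small, $L[u_n]$ is the rescaled flow at time $n$, up to an affine unitary motion.

Split $X=X^c\oplus X^s$ orthogonally, where $X^c=\operatorname{span}(\cos\psi,\sin\psi)$ and $\psi=\alpha_1+\alpha_2$. All modes in $X^s$ have $|k|^2\ge4$. So on $X$,
$$D\Phi(0)=\mathrm{Id}\oplus B,\qquad\|B\|\le e^{-1}.$$

Functions of $\psi$ are preserved by $\Psi$, and $\Phi=\Psi$ on them. Let $\Pi$ be the orthogonal projection of $X$ onto the complement of the functions of $\psi$. Then $\Pi u\in X^s$, and $\Pi\Phi u=\Pi\big(\Phi u-\Phi(u-\Pi u)\big)$. Hence, for a small fixed $\delta>0$,
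$$\|\Pi\Phi u\|\le\tfrac12\|\Pi u\|\qquad\text{when }u\in X,\ \|u\|\le\delta.\tag{16}$$

### The neutral modes

For $u=v(\psi)$, equation (15) reads
$$v_\tau=\arctan\frac{v''}{1+v'}+v=v''+v-v'v''+v'^2v''-\tfrac13v''^3+\dots\tag{17}$$
For $a\in\mathbb C$, put
$$U(a)=\operatorname{Im}\Big(ae^{i\psi}+\tfrac16a^2e^{2i\psi}+\tfrac1{48}a^3e^{3i\psi}\Big).$$
Substitute $v=U(a)$, with $a$ real, into the right side of (17). The terms of order at most three are
$$\big(-\tfrac12+\tfrac12\big)a^2\sin2\psi+\big(\tfrac16-\tfrac14+\tfrac14\big)a^3\sin\psi+\big(-\tfrac16+\tfrac12-\tfrac14-\tfrac1{12}\big)a^3\sin3\psi=\tfrac16a^3\sin\psi.$$
By translation invariance in $\psi$, if $\dot a=\frac16|a|^2a$ then $U(a(\tau))$ solves (17) up to an error $O(|a|^4)$. This is the dynamical counterpart of the cubic obstruction found in [ELS].

Use coordinates $u=U(a)+y$ on $X$, with $y\in X^s$. The preceding computation, together with $D\Phi(u)=D\Phi(0)+O(\|u\|)$, gives
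$$\begin{aligned}a_{n+1}&=a_n\big(1+\tfrac16|a_n|^2\big)+O\big(|a_n|^4+\|u_n\|\|y_n\|\big),\\ y_{n+1}&=By_n+O\big(|a_n|^4+\|u_n\|\|y_n\|\big).\end{aligned}\tag{18}$$

Let $\mathcal R=\{a\ne0,\ \|y\|\le|a|^3\}$, and decrease $\delta$ if necessary. If $u_n\in\mathcal R$ and $\|u_n\|\le\delta$, then (18) gives $u_{n+1}\in\mathcal R$ and
$$|a_{n+1}|^{-2}=|a_n|^{-2}-\tfrac13+O(|a_n|)\le|a_n|^{-2}-\tfrac14.\tag{19}$$
So an orbit that enters $\mathcal R$ eventually leaves the $\delta$-ball.

If $u_n\notin\mathcal R$ and $\|u_n\|\le\delta$, then $|a_n|^3\le\|y_n\|$, and (18) gives
$$\|y_{n+1}\|\le(e^{-1}+C\|u_n\|)\|y_n\|\le\tfrac12\|y_n\|,\qquad|a_{n+1}-a_n|\le C\|y_n\|.\tag{20}$$
Thus, if $u_1$ is small, then up to and including the first entry into $\mathcal R$,
$$\|u_n\|\le C\big(2^{-n}\|u_1\|\big)^{1/3}.\tag{21}$$

If the orbit never enters $\mathcal R$, then $a_n\to0$. Summing (20) gives $|a_n|\le C\|y_n\|$. Then (20) and (21) give
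$$\|u_n\|\le Ce^{-n}\|u_1\|.\tag{22}$$

### Definition of $G$

Write $\Phi(a,y)=(a+N^c,\ By+N^s)$, where $N^c$ and $N^s$ vanish to second order at $0$. The orbits with $\sup_n2^n\|u_n\|$ small are exactly the small solutions, in this weighted sequence space, of
$$y_n=B^{n-1}y_1+\sum_{1\le m<n}B^{n-1-m}N^s(u_m),\qquad a_n=-\sum_{m\ge n}N^c(u_m).$$
By the implicit function theorem, their initial points form a $C^2$ graph $a=h(y)$, with $h(0)=0$ and $Dh(0)=0$. This is the strong stable manifold.

Put $G_0(u)=a-h(y)$. By (19) and (22), a small $u_1$ satisfies $G_0(u_1)=0$ exactly when its orbit never enters $\mathcal R$. Define
$$G=-i\,G_0\circ\Phi.$$
Its derivative at $0$ is the one stated in Theorem A. In particular $G$ is a submersion near $0$.

### Proof of Theorem A(1)

If $G(u)=0$, then (22) holds. The rescaled flow at time $n$ is $Q_nL[u_n]+c_n$, where $Q_n\in U(2)$ and
$$Q_{n+1}=Q_n+O(e^{-n}),\qquad c_{n+1}=e^{1/2}c_n+O(e^{-n}).$$
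So $Q_n=Q+O(e^{-n})$ and $c_n=e^{n/2}x_0+O(e^{-n})$, for some $Q$ and $x_0$. Parabolic estimates give convergence at rate $e^{-\tau}=1-t$ in every $C^k$, also at non-integer times. In particular $T=1$. ∎

### Proof of Theorem A(2) and A(3)

It suffices to prove both statements along a subsequence of any sequence of smooth $u^j\to0$ in $C^{2,\beta}$ with $G(u^j)\ne0$.

Let $N_j$ be the first index with $\|u^j_{N_j}\|>\delta$. By smoothing, a subsequence of $u^j_{N_j}$ converges smoothly to a function $v\ne0$ with $\|v\|_{C^3}\le C\delta$. By (16), $v$ is a function of $\psi$. Since $\delta$ is small, $L[v]=L[\Gamma]$ for a curve $\Gamma$ as in Theorem B.

The tori $L[u^j]$ converge to $\mathbb T$ in $C^1$, so their entropies converge to $F(\mathbb T)$. Indeed, the Gaussian ratios at small scales are uniformly less than $2$, and those at the remaining scales converge uniformly. By monotonicity of the entropy,
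$$F(L[v])\le F(\mathbb T).$$

Suppose the rescaled flow of $L[v]$ converged to $\mathbb T$. Then $F$ would be constant along it, so it would be static. This would give $v=0$, which is false. By Theorem B(1), the flow of $L[v]$ therefore ends in a neck pinch, at some time $T'<1$.

By Theorem B(2), for large $j$ the flows of $L[u^j_{N_j}]$ end in neck pinches, at times $T_j'\to T'$. Before rescaled time $N_j$, the flow of $L[u^j]$ is graphical up to rigid motions, and hence embedded. This proves (2).

The singular time $T_j$ of $L[u^j]$ satisfies $1-T_j=e^{-N_j}(1-T_j')$. Hence
$$\log\frac1{1-T_j}=N_j+O(1).$$

It remains to estimate $N_j$; we drop the index $j$. The $C^2$ function $G_0\circ\Phi-G_0$ on $X$ vanishes on $\{G_0=0\}$ and has zero derivative at $0$. Hence, for small $u_n$,
$$|G_0(u_{n+1})-G_0(u_n)|\le C\|u_n\|\,|G_0(u_n)|.$$
Let $m$ be the first index with $u_m\in\mathcal R$. By (21), $\sum_{n\le m}\|u_n\|\to0$. It follows that
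$$|a_m|=(1+o(1))\,|G_0(u_m)|=(1+o(1))\,|G(u)|.$$
Using (21) again gives $m=O(\log(1/|G(u)|))$.

For each $\epsilon>0$, (19) allows only $O(\epsilon^{-2})$ steps with $|a_n|\ge\epsilon$. Every other step after time $m$ decreases $|a_n|^{-2}$ by $\frac13+O(\epsilon)$. Therefore $N-m=(3+o(1))|a_m|^{-2}$, which proves (3). ∎

### Proof of Theorem B(3)

The tori $L_{A_s}$ and $L_{A_{-s}}$ are unitarily equivalent, so assume $s>0$. Computing $w$ on $L_{A_s}$ shows that $L_{A_s}=L[\Gamma]$, where $\Gamma$ is the ellipse with a focus at $0$ given by
$$I(\psi)=\frac1{\cosh2s-\sinh2s\cos\psi}.$$
The function $I$ has mean $1$, is even, and is nonincreasing on $[0,\pi]$. These properties are preserved by the rescaled equation
$$I_\tau=\big(\arctan(I'/I)\big)'+I-1.$$
For the last property, apply the maximum principle to $I'$ on $[0,\pi]$.

Put
$$a(\tau)=\int_0^\pi(I-1)\cos\psi\,d\psi=\int_0^\pi|I'|\sin\psi\,d\psi,$$
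so that $a(0)>0$. Because $I$ has mean $1$,
$$\int_0^\pi|I-1|\,d\psi\le\frac2\pi\int_0^\pi|I'|\,\psi(\pi-\psi)\,d\psi\le Ca.$$

Suppose the first case of Theorem B(1) holds, so that $I\to1$ smoothly. Integration by parts gives
$$\dot a=\int_0^\pi\big(\arctan(I'/I)-I'\big)\sin\psi\,d\psi.$$
Interpolating against the uniform $C^7$ bound, we get
$$|\dot a|\le C\|I-1\|_{C^1}^2\le C\|I-1\|_{L^1}^{3/2}\le Ca^{3/2}.$$
Hence $a(\tau)\ge c(1+\tau)^{-2}$.

On the other hand, apply Theorem A to a late slice of the rescaled flow. Since $T=1$, case (1) holds, and so $a(\tau)=O(e^{-\tau})$. This is a contradiction. Thus the flow of $L_{A_s}$ ends in a neck pinch at $0$.

Finally, $L_{A_s}=L[u]$ with $u=2s\sin\psi+O(s^2)$. So $|G(u)|\sim2|s|$, and Theorem A(3) gives $\log\frac1{1-T}\sim\frac3{4s^2}$. ∎
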